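\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ki}{\mathcal K_\infty}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Oppenheim's Conjecture for Forms of Degree $d$ in $d+3$ Variables in Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

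\begin{document}

\begin{abstract}
We prove Oppenheim's conjecture for forms of any degree $d$ in $n\ge d+3$ variables over $\Fq(\!(x^{-1})\!)$ in large characteristic: every irrational form with nonsingular reduction takes a dense set of values at polynomial vectors. We also count the vectors whose value lies in a shrinking ball, with a power-saving error term. The proof compares the \'etale cohomology of the solution sets for different targets. Along the way, we show that large families of rational curves on the reduction are very free.
\end{abstract}
\maketitle

\section{Introduction}
A non-degenerate indefinite real quadratic form in at least three variables is either proportional to a rational form or takes a dense set of values at integer points. This is Oppenheim's conjecture, proved by Margulis \cite{Mar}. Eskin, Margulis and Mozes \cite{EMM} found the asymptotic distribution of the values, and Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY} obtained polynomial error terms for ternary forms. In positive characteristic, density is a theorem of Mohammadi \cite{Moh}. Recently, Han and Soffer Aranov \cite{HS} established Siegel's and Rogers' formulae in this setting, and deduced an asymptotic formula for almost every quadratic form.

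For a form of degree $d$ in $n$ variables, one expects about $T^{n-d}$ integer vectors of size $T$ with value in a fixed interval. Thus, slightly more than $d$ variables should suffice for density. Moment formulae confirm this for random forms in suitable families \cite{KY}, but they say nothing about a given form. Homogeneous dynamics applies to special forms with a large symmetry group, such as the determinant \cite{KO}, whereas a nonsingular form of degree $d\ge3$ has only finitely many symmetries. Results for such forms, beginning with Davenport and Heilbronn \cite{DH} and Schmidt \cite{Sch}, rest on the circle method and need many more variables.

Over function fields, Spencer \cite{Sp} treated diagonal inequalities in $O(d\log d)$ variables, and Spencer and Wooley \cite{SW} found small (possibly zero) values of any form in more than $d^2$ variables. For equations, Hase-Liu, building on work of Pugin and Sawin, recently obtained asymptotic formulae for $n>2d(d-1)$ in general \cite{HL1} and for $n>2d$ in Waring's problem \cite{HL2}, when $q$ is large. The range $n>2d$ is the most that square-root cancellation in individual exponential sums can give.

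In this paper, we prove density for individual forms of every degree in $d+3$ variables, over function fields of large characteristic. We begin by fixing notation.

\subsection{Function Fields}
Let $q$ be a power of a prime $p$. Put $\cR=\Fq[x]$, $\mathcal K=\Fq(x)$, $z=x^{-1}$, $\Ki=\Fq(\!(z)\!)$ and $\cO_\infty=\Fq[[z]]$. The absolute value is normalized by $|x|=q$, and $\|\cdot\|$ is the maximum norm on vectors and on coefficients of forms. We write $|I|$ for the Haar measure of $I\subseteq\Ki$, with $|\cO_\infty|=1$.

\subsection{Forms and Their Rational Approximations}
Let $F\in\Ki[X_1,\dots,X_n]$ be a form of degree $d\geq 2$, always scaled so that $\|F\|=1$. Its \emph{reduction} is $F_0=F\bmod z\in\Fq[X_1,\dots,X_n]$. We call $F_0$ \emph{nonsingular} if $\nabla F_0$ vanishes only at the origin over $\overline{\mathbb F}_q$. We call $F$ \emph{irrational} if it is not proportional to a form over $\mathcal K$.

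For a form $Q$ of degree $d$ over $\cR$, let $\operatorname{dist}(Q,F)=\min_{r\in\Ki}\|rF-Q\|$. A pair of integers $(h,s)$ with $h\ge0$ and $s\ge1$ is an \emph{approximation} of $F$ if some such $Q$ satisfies
\begin{equation}\label{eq:approx}
\|Q\|=q^h\quad\text{and}\quad \operatorname{dist}(Q,F)=q^{-s}.
\end{equation}
We say that $F$ has \emph{type $A$} if $\operatorname{dist}(Q,F)\gg_F\|Q\|^{-A}$ for all $Q\ne0$. Almost every form has type $2$, and an irrational form with algebraic coefficients has finite type by Liouville's inequality.

\subsection{Main Results}
Our first theorem requires no Diophantine condition.

\begin{theorem}\label{thm:Dense}
For every $d\ge2$ there is $p_0(d)$ such that the following holds for $p>p_0(d)$. Let $F$ be an irrational form of degree $d$ in $n\ge d+3$ variables with nonsingular reduction. Then $F(\cR^n)$ is dense in $\Ki$. More generally, it suffices that $\{\nabla F_0=0\}$ has codimension at least $d+3$ in $\A^n$.
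\end{theorem}

For example, this covers cubic forms in six variables, and all forms $\theta_1X_1^d+\dots+\theta_{d+3}X_{d+3}^d$ with $|\theta_i|=1$ and $\theta_1/\theta_2\notin\mathcal K$.

To count solutions, we divide the sphere of radius $q^t$ into sectors. For $c\in\Fq^n$, let
$$N_c(I,t)=\#\left\{\mathbf v\in\cR^n:\|\mathbf v-x^tc\|<q^t,\ F(\mathbf v)\in I\right\}.$$
Call a form $\Xi$ \emph{admissible} if it is non-constant and not divisible by $F_0$.

\begin{theorem}\label{thm:Count}
Let $n\ge d+3$ and $\delta=1/(32d^2)$. There is $C=C(n,d)$ such that, if $p>C$, every nonsingular $F_0$ over $\Fq$ has an admissible form $\Xi$ over $\overline{\mathbb F}_q$ of degree at most $C$ with the following property. Let $F$ have reduction $F_0$, let $(h,s)$ be an approximation of $F$, and let $t\ge C(h+s)$. Then
$$\left|\frac{N_c(I,t)}{q^{(n-d)t+1}|I|}-1\right|\le C^tq^{C-\delta s}$$
for every $c\in\Fq^n$ with $F_0(c)=0\ne\Xi(c)$, and every ball $I\subseteq\{|\xi|<q^{(d-1)t}\}$ with $|I|\ge q^{-\delta s}$.
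\end{theorem}

By the Lang--Weil estimate, the condition $\Xi(c)\neq0$ holds for all but a proportion $O_{n,d}(q^{-1})$ of the zeros of $F_0$. Choosing the approximation suitably gives the following.

\begin{theorem}\label{thm:Asymp}
Let $n,p,F_0$ and $c$ be as in Theorem \ref{thm:Count}, and let $F$ be an irrational form with reduction $F_0$. There are $\eta,q_0>0$, depending only on $n$ and $d$, such that if $q\ge q_0$, then for infinitely many $t$ we have
$$N_c(I,t)=q^{(n-d)t+1}|I|\left(1+O(q^{-\eta t})\right)$$
uniformly over all balls $I\subseteq\{|\xi|<q^{(d-1)t}\}$ with $|I|\ge q^{-\eta t}$. If $F$ has type $A$, this holds for all large $t$, with $\eta$ and $q_0$ depending also on $A$.
\end{theorem}

\begin{remark}
Some sectors must be excluded. If $n<2d$ is even, the form $\sum_i\theta_i(X_{2i-1}^d-X_{2i}^d)$ vanishes on a rational subspace of dimension $n/2>n-d$.

Theorem \ref{thm:Dense} is false for $n<d$. In that range the preimage of a ball has finite volume, so Siegel's formula \cite{HS} shows that $F\circ g$ has a discrete set of values for almost every $g\in\mathrm{SL}_n(\cO_\infty)$. We do not reach the cases $d\le n\le d+2$, nor forms with arbitrary reduction. Our constants $p_0$ and $C$ come from a compactness argument and are not explicit.
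\end{remark}

The solutions counted by $N_c(I,t)$ are the $\Fq$-points of an affine variety. Rescaling $z$ degenerates this variety into a space of rational curves on $\{F_0=0\}$, which does not depend on $I$. Our main geometric input concerns this space. For a nonsingular form $F_0$ of degree $d$ over an algebraically closed field $k$, let
$$M_t=\left\{v\in H^0(\PP^1,\cO(t))^n:F_0(v)=0\right\},\qquad E_v=\ker\left(\nabla F_0(v):\cO(t)^n\to\cO(dt)\right).$$
The \emph{slopes} of a vector bundle on $\PP^1$ are the degrees of its line bundle summands.

\begin{theorem}\label{thm:Free}
Let $n\ge d+3$. There are $\varepsilon,C_0>0$, depending only on $n$ and $d$, such that if $k$ has characteristic $p>C_0$, every nonsingular $F_0$ has an admissible form $\Xi$ of degree at most $C_0$ with the following property. For $t>C_0$,
$$\dim\left\{v\in M_t:\Xi(v)\ne0,\ E_v\text{ has a slope}<\varepsilon t\right\}\le(n-d-\varepsilon)t.$$
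\end{theorem}

In characteristic zero, Lehmann, Riedl and Tanimoto \cite{LRT} showed that non-free curves on a Fano variety have linearly growing codimension unless they come from accumulating maps. Browning and Sawin \cite{BS} bounded the non-free locus on hypersurfaces with $n$ exponentially large in $d$. We follow \cite{LRT} in passing from a large family to a subvariety and then studying adjoint divisors on it. However, here $p$ is fixed while $t\to\infty$, so inseparable families have to be allowed.

The irrationality of $F$ enters through a bound for the Jacobian of the degeneration, valid near most curves with large slopes (Proposition \ref{prop:Jac}). Near such a curve, moving the target $I$ is too small a perturbation to be seen by cohomology. Hence all targets have the same cohomology in high degrees, and it remains only to average over the target. The use of cohomological amplitude to count points goes back to Hooley and Katz \cite{Ho}. Its combination with exponential Betti number bounds for large fixed $q$ is taken from Sawin \cite{Saw}.

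\subsection{Structure of the Paper}
In \S\ref{sec:Free}, we prove Theorem \ref{thm:Free}. In \S\ref{sec:Compare}, we prove a general comparison theorem for point counts. We combine the two in \S\ref{sec:Opp} to obtain Theorems \ref{thm:Dense}, \ref{thm:Count} and \ref{thm:Asymp}. One statement in characteristic zero, Theorem \ref{thm:Big}, is used in \S\ref{sec:Free} and proved in \S\ref{sec:Big}. Throughout, $a=n-d\ge3$, and $H\subseteq\PP^{n-1}$ and $\widehat H\subseteq\A^n$ are the hypersurfaces defined by $F_0$.

\section{Large Families of Rational Curves}\label{sec:Free}
In this section, $k$ is algebraically closed of characteristic $p>d$, and sections of $\cO(t)$ are written as polynomials in $x$ of degree at most $t$.

\subsection{The Sheaf of Deformations}
A \emph{family} is an irreducible, reduced, locally closed subset $Z\subseteq M_t$. Let $\Bbbk=k(Z)$, and let $v\in\Bbbk[x]^n$ be the generic member. The space $\mathfrak d=\operatorname{Der}_k(\Bbbk)$ has dimension $\dim Z$ over $\Bbbk$. It acts on $\Bbbk(x)$, killing $x$, with field of constants $\Bbbk^p(x)$. Let $S_Z\subseteq E_v$ be the subsheaf generated by the sections $\partial v$, $\partial\in\mathfrak d$. The \emph{rank} of $Z$ is the rank of $S_Z$. Since $\partial\mapsto\partial v$ is injective,
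\begin{equation}\label{eq:dimZ}
\dim Z\le h^0(S_Z)=\deg S_Z+\operatorname{rk}S_Z.
\end{equation}

\begin{lemma}\label{lem:Cut}
If $S_Z$ has a slope smaller than an integer $j$, then every dense open subset of $Z$ contains a family of smaller rank and of dimension at least $\dim Z-nj$.
\end{lemma}
\begin{proof}
For $u\in Z(k)$, let $S_u\subseteq\cO(t)^n$ be generated by $T_uZ$. Shrinking $Z$, we may assume that it is smooth, that every $S_u$ has the same slopes as $S_Z$, and that every $S_u$ is a subbundle near a fixed point $x_0\in k$. Take a component of a non-empty fibre of $u\mapsto u\bmod(x-x_0)^j$. Its tangent vectors at $u$ are global sections of $S_u(-jx_0)$. This bundle has a negative slope, so they generate a subsheaf of smaller rank.
\end{proof}

The next lemma is a differential-algebraic variant of the algebraization arguments of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bo}.

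\begin{lemma}\label{lem:Alg}
Suppose that $S_Z$ has rank $r$ and that all of its slopes are at least $\varepsilon t>0$. Let $I_j$ be the space of polynomials of degree at most $j$ over $\Bbbk^p(x)$ that vanish at $v$. Then $I_j$ has codimension $\rho\le2(2j/\varepsilon+1)^r$, and it has Pl\"ucker coordinates in $\Bbbk^p[x]$ of degree at most $\rho jt$.
\end{lemma}
\begin{proof}
Let $y\in H^0(\cO(jt))^N$ be the vector of all monomials of degree at most $j$ in $v$. Let $V_i\subseteq\Bbbk(x)^N$ be spanned by the vectors $\partial_1\cdots\partial_{i'}y$ with $0\le i'\le i$, let $V_{-1}=0$, and let $V=\bigcup V_i$. As $V$ is stable under $\mathfrak d$, its reduced echelon basis is killed by $\mathfrak d$. Thus $V$ is defined over $\Bbbk^p(x)$, and $I_j$ is its annihilator. In particular, $\rho=\dim V$.

Let $\cV_i$ and $\cV$ be the subbundles of $\cO(jt)^N$ with generic fibres $V_i$ and $V$. For $\partial_1,\dots,\partial_i$ in the Lie algebra $\Bbbk(x)\otimes\mathfrak d$, the class of $\partial_1\cdots\partial_iy$ in $V_i/V_{i-1}$ is symmetric and $\Bbbk(x)$-multilinear. It vanishes if $\partial_iv=0$, so it depends only on $\partial_1v,\dots,\partial_iv$. For derivations in $\mathfrak d$, it is a global section of $\cV_i/\cV_{i-1}$. We obtain a generically surjective map $\operatorname{Sym}^iS_Z\to\cV_i/\cV_{i-1}$. Hence the target has rank $r_i\le\binom{i+r-1}{r-1}$ and degree at least $i\varepsilon tr_i$, so that
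$$\varepsilon t\sum_i ir_i\le\deg\cV\le\rho jt.$$
It follows that $\sum_{i>2j/\varepsilon}r_i\le\rho/2$, which gives the bound on $\rho$. The Pl\"ucker point of $V$ has degree $\rho jt-\deg\cV\le\rho jt$.
\end{proof}

\subsection{Results in Characteristic Zero}
We postpone the proof of the following theorem to \S\ref{sec:Big}.

\begin{theorem}\label{thm:Big}
Let $F_0$ be nonsingular over a field $k_0$ of characteristic zero, and let $\Omega\supseteq k_0$ be algebraically closed. Let $W\subsetneq\widehat H_\Omega$ be an irreducible closed subvariety of positive dimension on which no admissible form over $k_0$ vanishes identically. Let $\widetilde W$ be a smooth projective model of $W$ on which $v\mapsto(1:v)$ extends to a morphism $g:\widetilde W\to\PP^n$. Suppose that the reduced preimage $D$ of the hyperplane at infinity has simple normal crossings, and put $L=g^*\cO(1)$. Then $K_{\widetilde W}+D+aL$ is big.
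\end{theorem}

We also need two known results. Let $\pi:U\to T$ be a dominant morphism of projective varieties over an algebraically closed field of characteristic zero, with geometrically integral generic fibre.
\begin{itemize}
\item[(T)] (Weak toroidalization, \cite[Theorem 1.1]{ADK}.) After birational modifications, $U$ and $T$ are smooth and $\pi$ is toroidal with respect to simple normal crossings divisors $D_T$ and $D_U\supseteq\pi^{-1}(D_T)$. One can require the preimage of a given proper closed subset of $U$ to be a divisor contained in $D_U$. In particular, the map of logarithmic tangent bundles $T_U(-\log D_U)\to\pi^*T_T(-\log D_T)$ is surjective.
\item[(P)] (Positivity, \cite[Proposition 4.1]{Dr}; see also \cite[Theorem 2.11]{CP}.) Suppose that $U$ and $T$ are smooth. Let $\cF=\ker d\pi$ and $K_\cF=-c_1(\cF)$. Let $\Delta$ be an effective $\mathbb Q$-divisor such that, on a general fibre $Y$, the pair $(Y,\Delta|_Y)$ is log canonical and $\kappa(K_Y+\Delta|_Y)\ge0$. Then $K_\cF+\Delta$ is pseudo-effective.
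\end{itemize}

\subsection{Families of Small Rank}
\begin{proposition}\label{prop:Key}
Let $1\le r\le n-2$ and $\varepsilon>0$. There is $C_1=C_1(n,d,r,\varepsilon)$ such that, if $p>C_1$, every nonsingular $F_0$ has an admissible form $\Xi$ of degree at most $C_1$ with the following property. If $t>C_1$ and $Z\subseteq M_t$ is a family of rank $r$ such that $\Xi(v)\ne0$ and all slopes of $S_Z$ are at least $\varepsilon t$, then $\dim Z\le(a-C_1^{-1})t$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Passing to characteristic zero.} Suppose that the statement fails for each $C_1=i\in\mathbb N$, for a form $F_{0,i}$ over a field $k_i$ of characteristic $p_i>i$. Fix a non-principal ultrafilter, to which the words ``almost all $i$'' will refer. The ultraproduct $k^*$ of the $k_i$ is algebraically closed of characteristic zero, and the $F_{0,i}$ define a nonsingular form $F_0$ over it. Let $k_0\subseteq k^*$ be the countable field generated by its coefficients.

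Enumerate the admissible forms over $k_0$ as $\Xi_1,\Xi_2,\dots$, and represent $\Xi_j$ by forms $\Xi_{j,i}$ of the same degree over $k_i$. Let $\Xi^{(i)}$ be the product of $X_1$ and of those admissible $\Xi_{j,i}$ for which $\deg(\Xi_1\cdots\Xi_j)<i$. By assumption, there are $t_i>i$ and a family $Z_i$ of rank $r$, with generic member $v_i$, such that $\Xi^{(i)}(v_i)\ne0$, all slopes of $S_{Z_i}$ are at least $\varepsilon t_i$, and
\begin{equation}\label{eq:TooBig}
\dim Z_i>(a-1/i)t_i.
\end{equation}
Put $\Bbbk_i=k_i(Z_i)$, and let $\mathfrak K_0\subseteq\mathfrak K$ be the ultraproducts of the fields $\Bbbk_i^{p_i}(x)\subseteq\Bbbk_i(x)$. The $v_i$ define a point $v\in\widehat H(\mathfrak K)$ at which no $\Xi_j$ vanishes.

\smallskip\noindent\textbf{Step 2: The subvariety $W$.} Let $W$ be the Zariski closure of $v$ over $\mathfrak K_0$. By Lemma \ref{lem:Alg}, its affine Hilbert function is $O(j^r)$, so $\dim W\le r$. Sequences of derivations of the $\Bbbk_i$ define derivations $\partial$ of $\mathfrak K$, whose common field of constants is $\mathfrak K_0$. The vectors $\partial v$ are tangent to $W$ at its generic point and span a space of dimension $r$. Hence $\dim W=r<\dim\widehat H$. In characteristic zero, a field of constants is algebraically closed in the ambient field. Therefore $W$ is geometrically integral, and Theorem \ref{thm:Big} applies to it.

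Choose $j$ such that the ideal of $W$ is generated by its part of degree at most $j$. Let $\mathfrak K_1\subseteq\mathfrak K_0$ be generated over $k^*$ by the ratios of the Pl\"ucker coordinates of this part. Then $W$ is defined over $\mathfrak K_1$, with function field $\mathfrak K_1(v)$. By Lemma \ref{lem:Alg}, each element of $\mathfrak K_1(v)$ is represented by rational functions of degree $O(t_i)$ in $x$.

\smallskip\noindent\textbf{Step 3: A toroidal model.} Choose projective $k^*$-varieties $T$ and $U$ with function fields $\mathfrak K_1$ and $\mathfrak K_1(v)$, such that $\pi:U\to T$ and $g=(1:v):U\to\PP^n$ are morphisms. Apply (T) to the preimage of the hyperplane at infinity, and let $D_\infty$ be the union of the components of this preimage that dominate $T$. Put $L=g^*\cO(1)$, $D=D_\infty\cup\pi^{-1}(D_T)$, and
$$\cT=\ker\left(T_U(-\log D)\to\pi^*T_T(-\log D_T)\right).$$
The displayed map is surjective because $D\subseteq D_U$. Thus $\cT$ is a vector bundle of rank $r$. The inclusion $\cT\subseteq\cF$ is not surjective along any component of $D_\infty$, since such a component is generically smooth over $T$. So $-c_1(\cT)-K_\cF-D_\infty$ is effective.

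By Theorem \ref{thm:Big}, there is a rational number $0<a'<a$ such that $K_U+D_\infty+a'L$ is big on a general fibre of $\pi$. Apply (P) to $\Delta=D_\infty+\frac{a'}{m}D'$, where $m$ is large and $D'\in|mL|$ is general. We conclude that
\begin{equation}\label{eq:Psef}
a'L-c_1(\cT)\ \text{is pseudo-effective}.
\end{equation}

\smallskip\noindent\textbf{Step 4: Returning to characteristic $p_i$.} All of these data are of finite type over $k^*$. They therefore come from data over $k_i$ for almost all $i$, which we denote by the same letters; smoothness, normal crossings and the surjectivity above are preserved. The inclusion $k^*(U)\subseteq\mathfrak K$ gives morphisms $\sigma_i:\PP^1_{\Bbbk_i}\to U$ with $g\sigma_i=(1:v_i)$. They have the following properties for almost all $i$: the degree of $\sigma_i$ is $O(t_i)$, the map $\pi\sigma_i$ is defined over $\Bbbk_i^{p_i}$, and the image of $\sigma_i$ is not contained in any fixed proper closed subset of $U$. Adding an arbitrarily small ample class to \eqref{eq:Psef} makes it $\mathbb Q$-effective. Since $\deg\sigma_i^*L\le t_i$, it follows that
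\begin{equation}\label{eq:degT}
\deg\sigma_i^*\cT\le(a'+o(1))t_i
\end{equation}
along the ultrafilter.

We now drop the index $i$. Each $\partial\in\mathfrak d$ defines a section $\partial\sigma$ of $\sigma^*T_U$, namely $u\mapsto\partial(\sigma^*u)$. It is killed by $d\pi$, so it is a rational section of $\sigma^*\cT$. Its poles are those of the functions $\partial(\sigma^*u)/\sigma^*u$, where $u$ runs over local equations of components of $D$. These poles are simple. There is none at $x=\infty$, or at a place whose monic irreducible polynomial $P_\nu$ lies in $\Bbbk^p[x]$, since there $\partial$ kills a uniformizer.

The curve $\sigma$ meets $D_\infty$ only at $x=\infty$. Hence all poles lie in the reduced divisor $\mathfrak a$ formed by the finite places $\nu$ in the support of $(\pi\sigma)^*D_T$ with $P_\nu\notin\Bbbk^p[x]$. The finite part of $(\pi\sigma)^*D_T$ is defined by a polynomial $\prod P_\nu^{m_\nu}\in\Bbbk^p[x]$ of degree $O(t)$. Taking logarithmic derivatives gives $m_\nu\partial P_\nu=0$ for all $\nu$ and $\partial$. Thus $p\mid m_\nu$ for $\nu\in\mathfrak a$, and $\deg\mathfrak a=O(t/p)=o(t)$.

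The sections $\partial\sigma$ generate a subsheaf of $\sigma^*\cT(\mathfrak a)$, which $dg$ maps onto $S_Z$. As $S_Z$ and $\cT$ both have rank $r$, this subsheaf has full rank and is isomorphic to $S_Z$. By \eqref{eq:dimZ} and \eqref{eq:degT},
$$\dim Z\le\deg\sigma^*\cT+r\deg\mathfrak a+r\le(a'+o(1))t,$$
which contradicts \eqref{eq:TooBig}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Free}]
We take $p$ and $t$ large in terms of $n$ and $d$. We claim that for $0\le r\le n-2$ there are $\delta_r=\delta_r(n,d)>0$ and an admissible form $\Xi_r$ of degree $O_{n,d}(1)$, such that every family of rank at most $r$ with $\Xi_r(v)\ne0$ has dimension at most $(a-\delta_r)t$. For $r=0$, this follows from \eqref{eq:dimZ}.

Assume the claim for $r-1$, and put $\varepsilon_r=\delta_{r-1}/(4n)$. Let $Z$ have rank $r$, with $\Xi_{r-1}(v)\ne0$. If $S_Z$ has a slope smaller than $\varepsilon_rt$, then Lemma \ref{lem:Cut} gives
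\begin{equation}\label{eq:Cut}
\dim Z\le(a-\delta_{r-1})t+n\lceil\varepsilon_rt\rceil\le(a-\delta_{r-1}/2)t.
\end{equation}
For $r\le n-2$, the remaining families are covered by Proposition \ref{prop:Key} with $\varepsilon=\varepsilon_r$. A product of admissible forms is admissible, since $F_0$ is irreducible, so the claim follows.

Take $\Xi=\Xi_{n-2}$ and $\varepsilon=\varepsilon_{n-1}$, and let $Z$ be a family contained in the set in the theorem. If its rank is at most $n-2$, the claim applies. Otherwise $S_Z$ has full rank in $E_v$, so it has a slope smaller than $\varepsilon t$, and \eqref{eq:Cut} applies with $r=n-1$.
\end{proof}

\section{A Comparison Theorem for Point Counts}\label{sec:Compare}
Give a variable $\lambda$ weight $1$, and give the coordinates $v$ of $\A^M$ positive integer weights. For $1\le j\le m$, let $\Phi_j\in\Fq[\lambda,v]$ be weighted homogeneous of weight $j$. Let $J=\partial\Phi/\partial v$ be the Jacobian matrix, and for $y\in\Fq^m$ put
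$$X_y=\{v:\Phi(1,v)=y\},\qquad\Sigma=\{v:\Phi(0,v)=0\}.$$
Cohomology is taken over $\overline{\mathbb F}_q$, with coefficients in $\Lambda=\mathbb Q_l$ for a prime $l\ne p$. Let $\mathfrak b_y=\sum_i\dim H^i_c(X_y)$. The following theorem combines a Hooley--Katz type estimate with a local constancy argument in the spirit of Kisin \cite{Ki}.

\begin{theorem}\label{thm:Compare}
Let $B\subseteq\Sigma$ be a non-empty closed subset defined over $\Fq$, and let $N\ge0$. Assume the following.
\begin{itemize}
\item[$(*)$] If $O\supseteq\Fq$ is a discrete valuation ring, $\lambda\ne0$ lies in its maximal ideal, and $v\in O^M$ reduces to a point of $\Sigma\setminus B$, then $\lambda^NO^m\subseteq J(\lambda,v)O^M$.
\end{itemize}
If $y_j=y_j'$ for all $j\le2N+1$, then
$$\left|\#X_y(\Fq)-\#X_{y'}(\Fq)\right|\le2(\mathfrak b_y+\mathfrak b_{y'})\,q^{(\dim\Sigma+\dim B+3)/2}.$$
\end{theorem}
\begin{proof}
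For a scheme $\mathcal Y$ over the $\lambda$-line, let $\jmath:\mathcal Y^*\to\mathcal Y$ be the open set $\lambda\ne0$, and let $\Psi(\mathcal Y)$ be the restriction of $R\jmath_*\Lambda$ to $\lambda=0$. By the base change theorems, $\Psi$ is compatible with smooth pullback, and with pushforward along proper maps that are isomorphisms over $\lambda\neq0$. Put
$$\cX_y=\{(\lambda,v):\Phi_j(\lambda,v)=\lambda^jy_j\text{ for all }j\}.$$
Its fibre over $\lambda=0$ is $\Sigma$, and the weighted action of $\Gm$ identifies $\cX_y^*$ with $\Gm\times X_y$. The closure of each component of $\cX_y^*$ contains the origin, so $\dim\cX_y^*\le\dim\Sigma+1$.

\smallskip\noindent\textbf{Step 1: Contraction.} We claim that $R\Gamma_c(\cX_y,R\jmath_*\Lambda)=0$; this is the standard contraction principle. Let $\mathcal G$ be the Verdier dual of $R\jmath_*\Lambda$. It is $\Gm$-equivariant and has zero stalk at the origin. The action extends to a map $\mu:\A^1\times\cX_y\to\cX_y$ sending $\{0\}\times\cX_y$ to the origin. Hence $\mu^*\mathcal G=\jmath_!\Lambda_{\Gm}\boxtimes\mathcal G$. This complex has no cohomology, by the K\"unneth formula and the vanishing of $R\Gamma(\A^1,\jmath_!\Lambda)$. The identity of $R\Gamma(\cX_y,\mathcal G)$ factors through its cohomology, by restriction to $1\in\A^1$. This proves the claim. Consequently,
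$$H^i_c(\Gm\times X_y)\cong H^{i-1}_c(\Sigma,\Psi(\cX_y)).$$

\smallskip\noindent\textbf{Step 2: Removing $B$.} The constant sheaf on $\cX_y^*$ lies in perverse degrees at most $\dim\Sigma+1$. Affine direct images and restrictions to closed subsets are right t-exact \cite[Th\'eor\`eme 4.1.1 and \S1.4]{BBD}, so the same holds for $\Psi(\cX_y)|_B$. Therefore $H^i_c(B,\Psi(\cX_y))=0$ for $i>\dim\Sigma+\dim B+1$. With $U=\Sigma\setminus B$, we get
\begin{equation}\label{eq:Top}
H^i_c(\Gm\times X_y)\cong H^{i-1}_c(U,\Psi(\cX_y))\qquad\text{for }i>\dim\Sigma+\dim B+3.
\end{equation}

\smallskip\noindent\textbf{Step 3: Changing the target.} We show that $\Psi(\cX_y)|_U\cong\Psi(\cX_{y'})|_U$. Let
$$\cC=\left\{(\lambda,v,w)\in\cX_y\times\A^M:(\lambda,v+\lambda^{N+1}w)\in\cX_{y'}\right\}.$$
Its fibre over $\lambda=0$ is $\Sigma\times\A^M$; let $\mathrm{pr}$ be the projection to $\Sigma$. The involution $(\lambda,v,w)\mapsto(\lambda,v+\lambda^{N+1}w,-w)$ exchanges the roles of $y$ and $y'$, and it commutes with $\mathrm{pr}$. So it suffices to prove that the pullback map
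\begin{equation}\label{eq:Pull}
\Psi(\cX_y)\to R\mathrm{pr}_*\Psi(\cC)
\end{equation}
is an isomorphism over $U$.

By $(*)$, the locus in $\cX_y^*$ where $J$ is not surjective has closure disjoint from $U$. Remove this closure and $B$ from $\cX_y$, and call the result $\cX$. Then $\cX^*$ is smooth. Let $\widetilde\cX$ be the normalized blow-up of the reduced closure of $\cX^*$ along the ideal of $m\times m$ minors of $J$. The map $\widetilde\cX\to\cX$ is proper, and it is an isomorphism over $\lambda\ne0$.

Locally on $\widetilde\cX$, one minor divides all the others. After permuting columns, Cramer's rule gives $J=J_1(\mathrm{Id}\mid J_2)$, with $J_1$ square and $J_2$ regular. The matrix $\lambda^NJ_1^{-1}$ is regular in codimension one by $(*)$, hence regular by normality. By Taylor's formula and the hypothesis on $y$ and $y'$, the equations of $\cC$ have the form $\lambda^{N+1}Jw+\lambda^{2N+2}\Theta=0$, where $\Theta$ is polynomial in $(\lambda,v,w)$. Over $\lambda\ne0$, they are equivalent to
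$$(\mathrm{Id}\mid J_2)w+\lambda\,(\lambda^NJ_1^{-1})\,\Theta=0.$$
These local equations differ by invertible matrices on overlaps, and they define a closed subscheme $\widetilde\cC\subseteq\widetilde\cX\times\A^M$. It is smooth over $\widetilde\cX$ along $\lambda=0$, where it restricts to a vector bundle. Smooth base change and the acyclicity of affine space show that $\Psi(\widetilde\cX)\to R\mathrm{pr}_*\Psi(\widetilde\cC)$ is an isomorphism. The map $\widetilde\cC\to\cC\times_{\cX_y}\cX$ is also proper and an isomorphism over $\lambda\ne0$. Pushing forward to $U$ therefore shows that \eqref{eq:Pull} is an isomorphism there.

\smallskip\noindent\textbf{Step 4: Counting.} All of the above maps are defined over $\Fq$. Apply the Lefschetz trace formula to $\Gm\times X_y$ and to $\Gm\times X_{y'}$. By \eqref{eq:Top} and Step 3, the terms of degree $i>\dim\Sigma+\dim B+3$ agree. At most $2(\mathfrak b_y+\mathfrak b_{y'})$ eigenvalues of Frobenius remain, and those in degree $i$ have absolute value at most $q^{i/2}$ by Deligne's theorem \cite{De}.
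\end{proof}

\section{Oppenheim's Conjecture in Higher Degree}\label{sec:Opp}
Let $F$, $c$, $(h,s)$ and $t$ be as in Theorem \ref{thm:Count}, with $\Xi$ given by Theorem \ref{thm:Free}. We take $C$ so large that $p>\max\{C_0,d\}$, $t>C_0$, and $\min\{\varepsilon,1\}\,t\ge4(h+s)$. Implied constants depend only on $n$ and $d$ unless indicated. Sections of $\cO(j)$ are now written as elements of $P_j$, the space of polynomials in $z$ of degree at most $j$.

\subsection{The Degeneration}
Write $F=F(z;X)$ as a power series in $z$. The vectors in the sector of $c$ are $\mathbf v=x^tv$, where $v=c+v_1z+\dots+v_tz^t$. Give the coordinates of $v_i$ weight $i$. Put $\ell=\lfloor\delta s\rfloor$ and $m=dt+\ell$, and define $\Phi_1,\dots,\Phi_m$ by
$$F(\lambda z;v)\equiv\sum_{j=1}^m\Phi_j(\lambda,v)z^j\pmod{z^{m+1}}.$$
This is the setting of \S\ref{sec:Compare}, with $M=nt$ and $\Sigma=\{v\in M_t:v|_{z=0}=c\}$. Moreover,
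\begin{equation}\label{eq:Iy}
\#X_y(\Fq)=N_c(I_y,t),\qquad\text{where }I_y=\sum_{j=1}^my_jx^{dt-j}+z^{\ell+1}\cO_\infty.
\end{equation}

Let $Q$ satisfy \eqref{eq:approx}, and let $r$ attain the minimum in $\operatorname{dist}(Q,F)$. Then $\varrho=z^hr$ is a unit of $\cO_\infty$, and
\begin{equation}\label{eq:Gap}
\varrho F=Q^\flat+z^{h+s}G,
\end{equation}
where $Q^\flat=z^hQ$ has coefficients in $P_h$, and $\|G\|=1$. By the minimality of $r$, the reduction $G_0$ is not proportional to $F_0$. This gap in the expansion of $\varrho F$ is the only way in which the approximation is used.

For $0\ne v\in M_t$, let $b(v)$ be the degree of the divisor of common zeros of its coordinates on $\PP^1$. Since $F_0$ is nonsingular, the divisor of common zeros of $\nabla F_0(v)$ is $d-1$ times this divisor. Thus $E_v$ has rank $n-1$ and degree $at+(d-1)b(v)$.

\begin{definition}
A point $v\in\Sigma$ is \emph{good} if
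\begin{enumerate}
\item all slopes of $E_v$ are at least $4(h+s)$;
\item $b(v)\le s/(8d)$;
\item the section $G_0(v)$ of $\cO(dt)$ vanishes to order at most $s/4$ at $z=\infty$.
\end{enumerate}
Let $B$ be the closure of the constructible set of points that are not good. It is defined over $\Fq$ and contains $v=c$.
\end{definition}

\begin{lemma}\label{lem:Bad}
We have $\dim\Sigma\le at+O(1)$ and $\dim B\le at-\frac{s}{8d^2}+O(1)$.
\end{lemma}
\begin{proof}
Every $v\in\Sigma$ satisfies $\Xi(v)\ne0$, because $\Xi(c)\neq 0$. Write $v=gv'$, where $g$ is a section of $\cO(b)$, $b=b(v)$, and $v'\in M_e$ has no common zeros, with $e=t-b$. A family of such $v'$ has dimension at most $ae+O(1)$. Indeed, this is trivial for $e\le C_0$. For $e>C_0$, either Theorem \ref{thm:Free} bounds the dimension, or the generic $E_{v'}$ has non-negative slopes and the dimension is at most $h^0(E_{v'})=ae+n-1$. Hence
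$$\dim\{v\in\Sigma:b(v)=b\}\le b+a(t-b)+O(1)\le at-2b+O(1).$$
This bounds $\dim\Sigma$ and the locus where (2) fails. The locus where (1) fails has dimension at most $at-\varepsilon t\le at-s$, by Theorem \ref{thm:Free}.

Suppose that (1) and (2) hold but (3) fails, and put $\tau=\lceil s/8\rceil$. The jet of length $\tau$ of $v'$ at $z=\infty$ is then a jet on the smooth variety $\widehat H\setminus\{0\}$ along which $G_0$ vanishes. We claim that such jets form a set of dimension at most $(n-1)\tau-\tau/d^2+O(1)$. Fix the base point of the jet. By B\'ezout's theorem, the restriction of $G_0$ to $\widehat H$ has multiplicity $\mu\le d^2$ there. In suitable formal coordinates $u_1,\dots,u_{n-1}$, it is a unit times a monic polynomial of degree $\mu$ in $u_1$. Once the jets of $u_2,\dots,u_{n-1}$ are fixed and lifted to power series, $u_1$ must agree with one of the $\mu$ roots to order at least $\tau/\mu$. This leaves finitely many choices for its first $\lceil\tau/\mu\rceil$ coefficients, and the claim follows.

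The tangent space at $v'$ to a fibre of the jet map is $H^0(E_{v'}(-\tau))$. Since $E_{v'}=E_v(-b)$ has slopes at least $\tau$, this space has dimension $ae-(n-1)\tau+n-1$. So these $v'$ form a set of dimension at most $ae-\tau/d^2+O(1)$. Adding $b+1$ for the choice of $g$ completes the proof.
\end{proof}

\subsection{The Jacobian Estimate}
\begin{proposition}\label{prop:Jac}
Condition $(*)$ holds with $N=h+s$.
\end{proposition}
\begin{proof}
Let $O$, $\lambda$ and $v$ be as in $(*)$. Let $\kappa$ be the residue field, and denote reduction by a bar. Put $E=E_{\bar v}$, $\beta=(d-1)b(\bar v)\le s/8$, and $j=2(h+s)$. After dividing source and target by $z$ and multiplying by the unit $\varrho(\lambda z)$, the Jacobian becomes the map
$$P_{t-1}^n\to O[z]/z^m,\qquad w\mapsto\nabla Q^\flat(\lambda z;v)\cdot w+(\lambda z)^{h+s}\nabla G(\lambda z;v)\cdot w.$$
Let $V\subseteq\kappa[z]/z^m$ be the reduction of the module of all $f$ such that $\lambda^{h+s}f$ lies in the image. By Nakayama's lemma, it suffices to prove that $V=\kappa[z]/z^m$.

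Let $\gamma\in\kappa[z]$ be the greatest common divisor of the entries of $\nabla F_0(\bar v)$. Then $\deg\gamma\le\beta$ and $\gamma(0)\ne0$. Since $H^1(E(-1))=0$, reducing the image itself gives
\begin{equation}\label{eq:First}
\gamma P_{dt-1-\beta}\subseteq V.
\end{equation}

\smallskip\noindent\textbf{Step 1: A polynomial of large degree.} Let $u=t-1-j$, and let $\mathcal N$ be the kernel of
$$\nabla Q^\flat(\lambda z;v):P_u^n\to P_{u+(d-1)t+h}$$
over $O$. It is a direct summand, and its reduction is contained in $H^0(E(-1-j))$. The latter space is the kernel of a surjection from $P_u^n$ onto $\gamma P_{u+(d-1)t-\beta}$. Comparing ranks, we see that $\overline{\mathcal N}$ has codimension at most $h+\beta$ in $H^0(E(-1-j))$.

Let $o$ be the order of vanishing of $\nabla G_0(\bar v):E\to\cO(dt)$ at $z=\infty$. The section $\bar v$ of $E$ is mapped to $d\,G_0(\bar v)$, so $o\le s/4$. The slopes of $E(-1-j)$ are at least $o+h+\beta$. Its global sections therefore realize all jets of length $o+h+\beta+1$ at $z=\infty$, and the images of these jets under $\nabla G_0(\bar v)$ form a space of dimension $h+\beta+1$. Hence there is $w\in\mathcal N$ such that $\nabla G_0(\bar v)\cdot\bar w$ vanishes to order at most $o+h+\beta$ at $z=\infty$, as a section of $\cO(dt-1-j)$. The polynomial $\varphi=z^{h+s}\nabla G_0(\bar v)\cdot\bar w$ then satisfies
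\begin{equation}\label{eq:degphi}
s-o-\beta\le\deg\varphi-(dt-1-j)\le h+s.
\end{equation}
Applying the Jacobian to $w,zw,\dots,z^jw$ gives
\begin{equation}\label{eq:Second}
\varphi P_j\subseteq V.
\end{equation}

\smallskip\noindent\textbf{Step 2: The spaces \eqref{eq:First} and \eqref{eq:Second} span.} Put $e=dt-\beta-j$ and $R=\beta+\ell$, so that $m=e+j+R$. Write $\varphi/\gamma=f+z^e\psi$, where $f\in P_{e-1}$ and $\psi=\sum_{i\ge0}\psi_iz^i\in\kappa(z)$. Then $\gamma^{-1}V$ contains $P_{e+j-1}$ and $z^e\psi P_j$. It is therefore enough to show that the vectors $(\psi_i,\dots,\psi_{i+R-1})$, $0\le i\le j$, span $\kappa^R$. We may assume that $R\ge1$.

By \eqref{eq:degphi}, the function $\psi$ has a pole at $z=\infty$ of order
\begin{equation}\label{eq:Pole}
\deg\varphi-\deg\gamma-e\ge s-1-o-\beta\ge R,
\end{equation}
where we used that the integer $o+2\beta+\ell$ is at most $3s/4<s$. The total number of poles of $\psi$ is at most $\deg\varphi-e\le h+s+\beta-1\le j$.

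If the vectors do not span, a linear relation among their coordinates gives a non-zero $r_1\in\kappa[x]$ of degree less than $R$ such that the coefficients of $z^0,\dots,z^j$ in $r_1\psi$ vanish. Thus $r_1\psi-r_2$ vanishes to order at least $j+1$ at $z=0$, for some $r_2\in\kappa[x]$. This rational function has at most $j$ poles, so it is zero. But $\psi=r_2/r_1$ has a pole of order less than $R$ at $x=0$, which contradicts \eqref{eq:Pole}.
\end{proof}

\subsection{Proofs of the Main Theorems}
\begin{proof}[Proof of Theorem \ref{thm:Count}]
Let $Y=\{y\in\Fq^m:y_1=\dots=y_t=0\}$. The variety $X_y\subseteq\A^{nt}$ is defined by $m\le(d+1)t$ equations of degree at most $d$. Katz's bound \cite[Theorem 12]{Ka} gives $\mathfrak b_y\le3(d+2)^{nt+m}$. As $2(h+s)+1\le t$, Theorem \ref{thm:Compare}, Lemma \ref{lem:Bad} and Proposition \ref{prop:Jac} show that, for $C$ large enough,
\begin{equation}\label{eq:Diff}
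\left|\#X_y(\Fq)-\#X_{y'}(\Fq)\right|\le C^tq^{at-2\delta s+C}\qquad\text{for all }y,y'\in Y.
\end{equation}

For $j\le t$, the polynomial $\Phi_j(1,v)$ is the sum of the non-zero linear form $\nabla F_0(c)\cdot v_j$ and a function of $v_1,\dots,v_{j-1}$. Hence $\sum_{y'\in Y}\#X_{y'}(\Fq)=q^{nt-t}$, and the average of $\#X_{y'}(\Fq)$ over $Y$ is exactly $q^{nt-m}=q^{at-\ell}=q^{at+1}|I_y|$. Averaging \eqref{eq:Diff} over $y'$ and using \eqref{eq:Iy} gives the required estimate for the balls $I_y$, $y\in Y$. Every ball in the statement is a disjoint union of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Asymp}]
Let $D$ be the number of monomials of degree $d$, and let $s_0\ge1$. By linear algebra, there is a non-zero $r\in\cR$ of degree at most $Ds_0$ such that $z,\dots,z^{s_0}$ do not occur in any coefficient of $rF$. The polynomial part of $rF$ then gives an approximation $(h,s)$ with $h\le Ds_0$ and $s>s_0$. Here $s$ is finite because $F$ is irrational.

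For the first assertion, take $t=\lceil C(D+1)\rceil s$ and let $s_0\to\infty$. If $F$ has type $A$, then $s\le ADs_0+O_F(1)$, and for each large $t$ we take $s_0=\lfloor t/(2CD(A+1))\rfloor$. In both cases $t\ge C(h+s)$ and $s\ge\theta t$, where $\theta>0$ depends only on the permitted parameters. Put $\eta=\delta\theta/3$. If $q^\eta\ge C$ and $t$ is large, then $C^tq^{C-\delta s}\le q^{-\eta t}$, and Theorem \ref{thm:Count} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dense}]
We first reduce to a form in $d+3$ variables with nonsingular reduction. Write $F=\sum_i\theta_iG_i$, where the $\theta_i\in\Ki$ are linearly independent over $\mathcal K$, and the $G_i$ are linearly independent forms over $\mathcal K$. There are at least two terms. Let $g$ be an $n\times(d+3)$ matrix over $\Fq$, with first columns $g_1$ and $g_2$. The form $F\circ g$ is irrational provided that
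$$G_1(g_1)G_2(g_2)-G_1(g_2)G_2(g_1)\ne0,$$
and it has nonsingular reduction provided that $\operatorname{disc}(F_0\circ g)\ne0$. Both expressions are non-zero polynomials in $g$ of degree $O_d(1)$, the second by Bertini's theorem and the codimension hypothesis. So a suitable $g$ exists when $p_0(d)$ is large.

Now let $n=d+3$. Since $q\ge p>p_0(d)$, we may assume that $p>C$, that $q\ge q_0$, and, by the Lang--Weil estimate, that some $c\in\Fq^n$ satisfies $F_0(c)=0\ne\Xi(c)$. By Theorem \ref{thm:Asymp}, every ball contains a value of $F$.
\end{proof}

\section{Bigness of Adjoint Divisors}\label{sec:Big}
It remains to prove Theorem \ref{thm:Big}, whose notation we keep. The reduction to the case of Iitaka dimension zero and the passage to a terminal model are standard in the study of the Fujita invariant; see \cite{LTT}.

\begin{lemma}\label{lem:Proj}
Let $Y$ be a smooth projective variety over $\Omega$, and let $f:Y\to H_\Omega$ be generically finite onto its image. Assume that the induced map from $Y$ to the $k_0$-scheme $H$ is dominant, and put $L_1=f^*\cO(1)$. Then $K_Y+aL_1$ is effective. If $0<\dim Y<\dim H$, it is big.
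\end{lemma}
\begin{proof}
\textbf{Step 1: A section.} Spread $Y$ out to a smooth family $\mathcal Y$ over a smooth $k_0$-variety. The map $\mathcal Y\to H$ is dominant, hence generically smooth. The restriction of $T_{\mathcal Y}$ to $Y$ is an extension of a trivial bundle by $T_Y$. Keeping $\rho=\dim H-\dim Y$ suitable trivial summands, we obtain an extension
$$0\to T_Y\to\mathcal E\to\cO_Y^\rho\to0$$
and a map $\mathcal E\to f^*T_H$ that is generically an isomorphism. Its determinant defines an effective divisor $R\sim K_Y+aL_1$. If $\rho>0$, projecting to a trivial summand also gives a non-zero section $\omega$ of $f^*\Omega^1_H$ on $Y\setminus R$.

\smallskip\noindent\textbf{Step 2: A terminal model.} Suppose that $0<\dim Y<\dim H$ and that $K_Y+aL_1$ is not big. Resolve its Iitaka fibration, and replace $Y$ by the geometric generic fibre. The hypotheses are preserved, so Step 1 applies to the new $Y$, and now $\kappa(K_Y+aL_1)=0$. On a curve this divisor has degree at least $a-2>0$, so $\dim Y\ge2$.

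Let $\Delta=\frac amD'$, where $m>a$ and $D'$ is cut out on $Y$ by a general form of degree $m$. Then $D'$ is smooth, irreducible and big, and the pair $(Y,\Delta)$ is terminal. A klt pair with big boundary and pseudo-effective log canonical divisor has a log terminal model, on which that divisor is semiample \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}. Let $(Y',\Delta')$ be such a model of $(Y,\Delta)$. Since $\kappa=0$, we have $K_{Y'}+\Delta'\sim_{\mathbb Q}0$, so all components of $R$ are contracted. Conversely, every contracted divisor lies in $R$, so $D'$ is not contracted. Discrepancies do not decrease on passing to $(Y',\Delta')$, and they increase strictly for contracted divisors. Hence $(Y',\Delta')$ is terminal.

In particular, $Y'$ is smooth in codimension two \cite[Corollary 5.18]{KM}. The rational map $f:Y'\dashrightarrow H$ is also defined in codimension two. Indeed, along a codimension two component of its base locus, $\Delta'$ would have multiplicity at least $a>1$, and blowing it up would give a negative discrepancy. Thus $f$ is a morphism on a smooth open set $Y^\circ\subseteq Y'$ whose complement has codimension at least three. Outside a subset of codimension two, $Y'$ is isomorphic to an open subset of $Y\setminus R$. So $\omega$ extends to a section of $f^*\Omega^1_H$ on $Y^\circ$.

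\smallskip\noindent\textbf{Step 3: Vanishing.} A general complete intersection surface $S\subseteq Y'$ is smooth, projective and contained in $Y^\circ$. Moreover, $\omega|_S\ne0$, and $L_1|_S$ is nef and big. On $S$, we have the exact sequence
$$0\to L_1^{-d}\to f^*\Omega^1_{\PP^{n-1}}\to f^*\Omega^1_H\to0.$$
The middle term embeds in $(L_1^{-1})^{\oplus n}$, so it has no sections. By the Kawamata--Viehweg vanishing theorem, $H^1(S,L_1^{-d})=0$. Hence $H^0(S,f^*\Omega^1_H)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Big}]
Passing to a higher model adds an effective exceptional divisor to the pullback of $K_{\widetilde W}+D$, so we may choose the model freely. Let $Y$ be a resolution of the closure of the image of $W\setminus\{0\}$ in $H_\Omega$. It satisfies the hypotheses of Lemma \ref{lem:Proj}. We may assume that $\widetilde W\to Y$ is a morphism, and we omit pullbacks from the notation. The divisor $L-L_1$ is effective.

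If $\dim W=\dim Y$, then $K_{\widetilde W}-K_Y$ is effective. Hence so is $K_{\widetilde W}+aL$, by Lemma \ref{lem:Proj}. The divisor $D$ is big, being the support of a member of $|L|$. Their sum is therefore big.

Otherwise $W$ is a cone, and $\dim Y<\dim H$ because $W\ne\widehat H_\Omega$. Take $\widetilde W$ to be the corresponding $\PP^1$-bundle over $Y$. Its section at infinity is $D\sim L$, its zero section is $D_0\sim L-L_1$, and $K_{\widetilde W}+D+D_0\sim K_Y$. For rational $\eta>0$,
$$K_{\widetilde W}+D+aL\sim_{\mathbb Q}\big(K_Y+(a-\eta)L_1\big)+(a-1-\eta)D_0+\eta L.$$
For small $\eta$, the first term is $\mathbb Q$-effective by Lemma \ref{lem:Proj}, or zero if $Y$ is a point. The second term is effective, and the third is big.
\end{proof}

\begin{thebibliography}{LMWY}
\bibitem[ADK]{ADK} D. Abramovich, J. Denef and K. Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013); arXiv:1010.6171.
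\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BM]{BM} F. Bogomolov and M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation Theory in Algebraic Geometry, Springer, 2016.
\bibitem[Bo]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[BS]{BS} T. Browning and W. Sawin, \emph{Free rational curves on low degree hypersurfaces and the circle method}, arXiv:1810.06882.
\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier 65 (2015); arXiv:1303.3169.
\bibitem[DH]{DH} H. Davenport and H. Heilbronn, \emph{On indefinite quadratic forms in five variables}, J. London Math. Soc. 21 (1946).
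\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Dr]{Dr} S. Druel, \emph{On foliations with nef anti-canonical bundle}, Trans. Amer. Math. Soc. 369 (2017); arXiv:1507.01348.
\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem[HS]{HS} J. Han and N. Soffer Aranov, \emph{Quantitative Oppenheim conjecture for random quadratic forms and optimal variance bounds in function fields}, arXiv:2606.16699.
\bibitem[HL1]{HL1} M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.
\bibitem[HL2]{HL2} M. Hase-Liu, \emph{The asymptotic in Waring's problem over function fields beyond twice the degree}, arXiv:2609.11888.
\bibitem[Ho]{Ho} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. Katz, J. Number Theory 38 (1991).
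\bibitem[Ka]{Ka} N. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001), 29--44.
\bibitem[KY]{KY} D. Kelmer and S. Yu, \emph{Values of random polynomials in shrinking targets}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[KO]{KO} W. Kim and H. Oh, \emph{Determinant values on lattices}, arXiv:2607.18038.
\bibitem[Ki]{Ki} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem[LRT]{LRT} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free curves on Fano varieties}, arXiv:2304.05438.
\bibitem[LTT]{LTT} B. Lehmann, S. Tanimoto and Y. Tschinkel, \emph{Balanced line bundles on Fano varieties}, J. Reine Angew. Math. 743 (2018).
\bibitem[LMWY]{LMWY} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang, \emph{Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms}, arXiv:2503.21064.
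\bibitem[Mar]{Mar} G. Margulis, \emph{Discrete subgroups and ergodic theory}, in Number Theory, Trace Formulas and Discrete Groups, Academic Press, 1989.
\bibitem[Moh]{Moh} A. Mohammadi, \emph{Unipotent flows and isotropic quadratic forms in positive characteristic}, Int. Math. Res. Not. (2011).
\bibitem[Saw]{Saw} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).
\bibitem[Sch]{Sch} W. Schmidt, \emph{Diophantine inequalities for forms of odd degree}, Adv. Math. 38 (1980).
\bibitem[Sp]{Sp} C. Spencer, \emph{Diophantine inequalities in function fields}, Bull. London Math. Soc. 41 (2009).
\bibitem[SW]{SW} C. Spencer and T. Wooley, \emph{Diophantine inequalities and quasi-algebraically closed fields}, Israel J. Math. 191 (2012).
\end{thebibliography}
\end{document}
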